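\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\Q{{\mathbb Q}}
\def\cat{{\rm cat}_0}

\title{Uniform exponential growth in loop homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a 1-connected rationally hyperbolic space of formal dimension $N$,
and let $\alpha$ be the exponential growth rate of its rational homotopy groups.
We prove that $\alpha>1/(600\,N\,\cat X)$. In particular $\alpha>1/(300N^2)$,
whatever the Betti numbers of $X$. For bounded category the order $1/N$ is
optimal. Using the Hodge decomposition, we then prove that the Betti numbers of
the free loop space satisfy $b_k(LX)\geq c\,e^{\alpha k}/(k\sqrt{\log k})$ for
infinitely many $k$. This is optimal up to the factor $\sqrt{\log k}$.
We give applications to closed geodesics and to topological entropy.
\end{abstract}

\section{Introduction}

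Throughout, $X$ is a 1-connected space whose rational cohomology is finite
dimensional, with top degree $N$. We put $v_k=\dim\pi_k(X)\otimes\Q$ and we assume
that $X$ is {\it rationally hyperbolic}, that is $\sum v_k=\infty$. The
{\it log index} of $X$ is
$$\alpha=\limsup_{k\to\infty}\frac{\log v_k}{k}\,,\qquad\mbox{and we write}\quad
\rho=e^{-\alpha}.$$
F\'elix, Halperin and Thomas proved that $0<\alpha<\infty$, and that the sum of the
$v_i$ over $N-1$ consecutive degrees near $k$ is $e^{\alpha k+o(k)}$
\cite{FHT,FHT09}.

When $X$ is a closed manifold, the homology of the free loop space $LX$ is a
BV-algebra. F\'elix and Thomas \cite{FT} identified it with a Hochschild
cohomology and related its operations to its Hodge decomposition. The size of this
algebra controls the number of closed geodesics of a generic metric.
Vigu\'e-Poirrier \cite{V} conjectured that it grows exponentially. After special
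cases such as those in \cite{V,La}, the recent preprint \cite{E} settles the
conjecture and shows that the exponential rate is again $\alpha$.

These results do not say how small $\alpha$ can be. The wedge $S^N\vee S^N$ has
$\alpha=\log 2/(N-1)$, which suggests:

\vspace{3mm}\noindent{\bf Question 1.} {\it Is $1/\alpha$ bounded by a polynomial
in $N$, independently of $X$? Is it even bounded by a constant multiple of $N$?}

\vspace{2mm}
An exponential rate also ignores subexponential factors. For $S^3\vee S^3$ the
Betti numbers $b_{2j}(LX)$ and $b_{2j+1}(LX)$, $j\geq1$, both count the binary
necklaces of length $j$. Hence they have the order $e^{\alpha k}/k$ that one knows
from the prime geodesic theorem.

\vspace{3mm}\noindent{\bf Question 2.} {\it Does $b_k(LX)$ always reach the order
$e^{\alpha k}/k$?}

\vspace{2mm}
Our main result answers the first part of Question 1. Write $\cat X$ for the
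rational Lusternik--Schnirelmann category; it is at most $N/2$.

\vspace{3mm}\noindent{\bf Theorem 1.} {\it For every rationally hyperbolic $X$,
$$\alpha\;>\;\frac{1}{600\,N\,\cat X}\;\geq\;\frac1{300\,N^2}\,.$$}

The wedge $S^N\vee S^N$ has category one, so the first bound has the optimal order
in $N$ on every class of spaces of bounded category.

Question 1 is a topological form of the Schinzel--Zassenhaus problem. If $X$ is
coformal, the Poincar\'e series of $\Omega X$ is the inverse of an integral
polynomial of degree less than $N$, and Dimitrov's theorem \cite{D} on algebraic
integers gives $\alpha\geq\log2/(4N)$. In general this series need not be
rational \cite{An1}, and no such arithmetic argument is available. We deduce
Theorem 1 from the following inequality.

\vspace{3mm}\noindent{\bf Proposition 1.} {\it For every integer $n\geq4$,
$$\sum_{k\geq n}v_k\,\rho^{k}\,16^{-k/n}\;\leq\;\frac{16}{5}\,\cat X\,.$$
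In particular $v_k\leq 52\,(\cat X)\,e^{\alpha k}$ for all $k\geq4$.}

\vspace{2mm}
The linear dependence on the category is optimal, because replacing $X$ by $X^j$
multiplies both sides by $j$.

The idea of applying the mapping theorem to the connected covers of $X$, so that
the generators in one range of degrees force new generators in higher degrees, is
due to F\'elix, Halperin and Thomas \cite[\S33]{FHT}. Homotopy ranks on dyadic
intervals are estimated along these lines in \cite[\S2.3]{C}, with constants of
factorial size in $N$. These arguments count the products of $\cat X+1$ generators.
We compare instead the full Poincar\'e series of two cohomology algebras, and this
is what makes the constant linear.

For Question 2, write $P_Y(t)=\sum b_k(Y)t^k$ for the rational Poincar\'e series of
a space $Y$.

\vspace{3mm}\noindent{\bf Theorem 2.} {\it For $0<t<\rho$,
$$P_{LX}(t)\;\geq\;\frac18\sqrt{(1-\rho)\log P_{\Omega X}(t)}-\frac12\,.$$
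Consequently there is $c=c(X)>0$ such that, for infinitely many $k$,
$$b_k(LX)\;\geq\;c\,\frac{e^{\alpha k}}{k\sqrt{\log k}}\,.$$}

The equality of the exponential rates is due to \cite{E}. What Theorem 2 adds is
the subexponential factor. Its proof does not use \cite{E}.

The two theorems fall short of complete answers. We do not prove $\alpha\geq c/N$
for spaces of unbounded category, and we do not remove the factor $\sqrt{\log k}$.

In Riemannian geometry they give:

\vspace{3mm}\noindent{\bf Proposition 2.} {\it Let $M$ be a 1-connected rationally
hyperbolic closed manifold of dimension $N$, with a smooth Riemannian metric.
\begin{enumerate}
\item If the metric is bumpy then, for some $c>0$ and infinitely many $k$, there
are at least $c\,e^{\alpha k}/(k\sqrt{\log k})$ circles of closed geodesics of Morse
index $k-1$ or $k$, iterates included. Here $\alpha>1/(300N^2)$.
\item If ${\rm Ric}\geq N-1$, the topological entropy of the geodesic flow is
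larger than $1/(1000N^2)$.
\end{enumerate}}

Section 2 fixes notation and states the results that we quote. Section 3 contains
two comparison lemmas. We prove Proposition 1 and Theorem 1 in Section 4,
Theorem 2 in Section 5, and Proposition 2 in Section 6.

\section{Sullivan models and Poincar\'e series}

\subsection{Series}

All vector spaces are over $\Q$. For a graded vector space $E=E^{\geq0}$ of finite
type we put $E(t)=\sum\dim E^k\,t^k$. The symbol $\preccurlyeq$ denotes the
coefficientwise inequality of power series. It implies the numerical inequality at
each $t>0$.

\subsection{The minimal model}

Let $(\Lambda V,d)$ be the minimal Sullivan model of $X$. Then $V=V^{\geq2}$,
$\dim V^k=v_k$ and $dV\subset\Lambda^{\geq2}V$. For $n\geq2$, dividing by the ideal
generated by $V^{<n}$ gives a minimal Sullivan algebra $(\Lambda V^{\geq n},d)$.
Put $m=\cat X$; we have $1\leq m\leq N/2$. We use two classical theorems.

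\vspace{2mm}\noindent{\bf (A) Mapping theorem} \cite[Theorem 29.5]{FHT}. {\it The
category of $(\Lambda V^{\geq n},d)$ is at most $m$. In particular the projection
$\Lambda V^{\geq n}\to\Lambda V^{\geq n}/\Lambda^{>m}V^{\geq n}$ is injective in
cohomology.}

\vspace{2mm}\noindent{\bf (B) Halperin's gap theorem} \cite{H},
\cite[Theorem 33.3]{FHT}. {\it If $X$ is rationally hyperbolic then, for each
$k\geq1$, there is an $i$ with $k<i\leq k+N$ and $v_i\neq0$.}

\subsection{Minimal modules and loop spaces}

A {\it minimal module} is a differential graded $(\Lambda V,d)$-module
$Q=(\Lambda V\otimes E,d)$ with $E=E^{\geq0}$ of finite type and
$dE\subset\Lambda^+V\otimes E$. Since $\Lambda^+V$ lies in degrees $\geq2$, we have
$dE^j\subset\Lambda V\otimes E^{<j}$. Hence $Q$ is semifree, and
$Q\otimes_{\Lambda V}\Q=(E,0)$.

Define $\bar V$ by $\bar V^k=V^{k+1}$. The model of the path space fibration is a
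minimal module
$$\mathcal P=(\Lambda V\otimes\Lambda\bar V,D)$$
whose augmentation $\mathcal P\to\Q$ is a quasi-isomorphism, and
$H^*(\Omega X)\cong\Lambda\bar V$ \cite[\S16]{FHT}. We abbreviate
$$P(t)=P_{\Omega X}(t)=\sum_k u_kt^k
=\prod_{k\ {\rm odd}}(1+t^k)^{v_{k+1}}\prod_{k\ {\rm even}}(1-t^k)^{-v_{k+1}}.$$
For $0<t<1$ this product converges exactly when $\sum v_kt^k$ does. Both series
therefore have radius of convergence $\rho$. We have $\rho\leq1$ because $V$ is
infinite dimensional, and $\rho>0$ because the bar construction gives
$P(t)\preccurlyeq(1-\sum_{i\geq2}b_i(X)t^{i-1})^{-1}$.

\section{Two comparison lemmas}

The first lemma limits the amount of cohomology that one new generator can destroy.

\vspace{3mm}\noindent{\bf Lemma 1.} {\it Let $B=B^{\geq0}$ be a commutative cochain
algebra of finite type, and let $C=(B\otimes\Lambda w,d)$, where $|w|>0$ and
$dw\in B$. Then
$$H(B)(t)\;\preccurlyeq\;\frac{H(C)(t)}{1-t^{|w|+1}}\,.$$}

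\noindent{\bf Proof.} Suppose that $|w|$ is odd, and let $f\in H^{|w|+1}(B)$ be the
class of $dw$. By the Gysin sequence, $H(B)/fH(B)$ injects into $H(C)$. If $F$ is a
graded complement of $fH(B)$ in $H(B)$, induction on the degree gives
$H(B)=\sum_{j\geq0}f^jF$. The inequality follows.

Suppose that $|w|$ is even. Then $\partial/\partial w:C\to C$ is a chain map of
degree $-|w|$. In characteristic zero it is surjective with kernel $B$. The exact
sequence
$$H^{k-1-|w|}(C)\longrightarrow H^k(B)\longrightarrow H^k(C)$$
gives $H(B)(t)\preccurlyeq(1+t^{|w|+1})H(C)(t)$, which is stronger than the claim.
\hfill$\square$

\vspace{3mm}
The second lemma is the standard estimate from the Serre spectral sequence, written
for modules.

\vspace{3mm}\noindent{\bf Lemma 2.} {\it For a minimal module
$Q=(\Lambda V\otimes E,d)$,
$$H(Q)(t)\preccurlyeq P_X(t)\,E(t)\qquad\mbox{and}\qquad
E(t)\preccurlyeq H(Q)(t)\,P(t)\,.$$}

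\noindent{\bf Proof.} Let $C=C^{\geq0}$ be a differential $\Lambda V$-module of
finite type. The complex $C\otimes_{\Lambda V}Q$ is filtered by the subcomplexes
$C\otimes E^{\leq j}$. The filtration is finite in each degree, and its quotients
are the complexes $C\otimes(E^j,0)$. Hence
$$H(C\otimes_{\Lambda V}Q)(t)\preccurlyeq H(C)(t)\,E(t)\,.$$
Taking $C=\Lambda V$ gives the first inequality.

Now apply the same estimate with $Q$ in the role of $C$ and $\mathcal P$ in the role
of the minimal module. We obtain
$H(Q\otimes_{\Lambda V}\mathcal P)(t)\preccurlyeq H(Q)(t)P(t)$. As $Q$ is semifree,
$H(Q\otimes_{\Lambda V}\mathcal P)\cong H(Q\otimes_{\Lambda V}\Q)=E$.
\hfill$\square$

\section{A lower bound for the log index}

We first show that the generators of degree between $n$ and $2n-2$ cannot outweigh
the later ones by much.

\vspace{3mm}\noindent{\bf Lemma 3.} {\it Let $n\geq2$, and let $0<s<\rho$ satisfy
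$s^n\leq1/16$. Put
$$\lambda=\sum_{k=n}^{2n-2}v_ks^k\,,\qquad \tau=\sum_{k\geq2n-1}v_ks^k\,.$$
Then $\lambda\leq2m+2\tau$.}

\vspace{2mm}\noindent{\bf Proof.} Write $Z=(\Lambda V^{\geq n},d)$. Fix a
homogeneous basis of $V^{\geq n}$, ordered by degree. For a basis element $v$ put
$x_v=s^{|v|}$, so that $x_v\leq1/16$.

Decomposable elements of $Z$ have degree at least $2n$. The generators of degree at
most $2n-2$ are therefore cocycles, and they generate a subalgebra $B$ with zero
differential. Adjoin the other generators to $B$ one at a time and apply Lemma 1 at
each step. The cohomology in a given degree stabilizes after finitely many steps.
Hence
$$B(t)\;\preccurlyeq\;H(Z)(t)\prod_{|v|\geq2n-1}(1-t^{|v|+1})^{-1}.\eqno(1)$$

We evaluate at $t=s$. On the left, $B(s)\geq\prod_{|v|\leq2n-2}(1+x_v)$. On the
right, (A) gives $H(Z)(s)\leq(\Lambda^{\leq m}V^{\geq n})(s)$. Give each monomial of
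length $j$ the extra weight $4^{m-j}$, which is at least $1$ when $j\leq m$. This
shows that
$$H(Z)(s)\;\leq\;4^m\prod_{|v|\geq n}(1-x_v/4)^{-1}.$$
Since $s^{|v|+1}\leq x_v$, inequality (1) yields
$$\prod_{|v|\leq2n-2}(1+x_v)\;\leq\;
4^m\prod_{|v|\geq n}(1-x_v/4)^{-1}\prod_{|v|\geq2n-1}(1-x_v)^{-1}.$$
The products converge because $s<\rho$. For $0\leq x\leq1/16$ we have
$$\log(1+x)\geq\tfrac{31}{32}\,x\,,\qquad-\log(1-x/4)\leq\tfrac{16}{63}\,x\,,\qquad
-\log(1-x)\leq\tfrac{16}{15}\,x\,.$$
Taking logarithms, we get
$$\left(\tfrac{31}{32}-\tfrac{16}{63}\right)\lambda\;\leq\;
m\log4+\left(\tfrac{16}{63}+\tfrac{16}{15}\right)\tau\,.$$
The coefficient of $\lambda$ exceeds $0.7$, and those of $m$ and $\tau$ are less
than $1.4$. \hfill$\square$

\vspace{3mm}\noindent{\bf Proof of Proposition 1.} Fix $0<t<\rho$ and put
$$G(n)=\sum_{k\geq n}v_k\,t^k\,16^{-k/n}\,,\qquad G=\sup_{n\geq4}G(n)\,.$$
The supremum is finite, since it is at most $\sum v_kt^k$.

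Let $n\geq4$ and apply Lemma 3 with $s=t\cdot16^{-1/n}$. It gives
$$G(n)=\lambda+\tau\leq2m+3\tau\,.$$
For $k\geq2n-1$ we have
$$\frac kn-\frac k{2n-1}=\frac{k\,(n-1)}{n\,(2n-1)}\;\geq\;\frac{n-1}n\;\geq\;\frac34\,.$$
Therefore $\tau\leq16^{-3/4}\,G(2n-1)\leq G/8$. It follows that
$G\leq2m+\frac38G$, that is $G\leq16m/5$.

Now let $t$ increase to $\rho$ and use monotone convergence. The last assertion of
the proposition follows by keeping only the term $k=n$. \hfill$\square$

\vspace{3mm}\noindent{\bf Proof of Theorem 1.} Put $K=300m$, $n=KN$ and
$\beta=\alpha n+\log16$. Then $\rho^k\,16^{-k/n}=e^{-\beta k/n}$.

By (B), for each $j\geq1$ there is a degree $k$ with $n+(j-1)N<k\leq n+jN$ and
$v_k\geq1$. Proposition 1 gives
$$\frac{16}5\,m\;\geq\;\sum_{j\geq1}e^{-\beta(1+j/K)}
\;=\;\frac{e^{-\beta}}{e^{\beta/K}-1}\,.\eqno(2)$$

Suppose that $\alpha n\leq1/2$. Then $\beta<3.28$, so $e^{-\beta}>0.0376$. Since
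$e^u-1\leq u(1+u)$ for $0\leq u\leq1$, and $K\geq300$, we also have
$e^{\beta/K}-1<3.32/K$. The right side of (2) is then larger than
$0.0113\,K=3.39\,m$. This contradicts (2).

Hence $\alpha>1/(2n)=1/(600\,Nm)$. The second inequality follows from $m\leq N/2$.
\hfill$\square$

\section{The Hodge decomposition and the growth of $H^*(LX)$}

Let $S$ be the derivation of $\Lambda V\otimes\Lambda\bar V$ with $Sv=\bar v$ and
$S\bar v=0$. By \cite{VS}, the formula $d\bar v=-S(dv)$ defines a Sullivan model of
$LX$. Since $dv$ is decomposable, $d\bar v\in\Lambda^+V\otimes\bar V$. The model is
therefore the direct sum of the minimal modules $\Lambda V\otimes\Lambda^r\bar V$,
$r\geq0$. Their cohomologies $H^*_{[r]}(LX)$ are the Hodge summands of
\cite[\S6]{FT}.

Put $T_r(t)=H^*_{[r]}(LX)(t)$, so that $P_{LX}=\sum_rT_r$. Lemma 2 gives
$$T_r(t)\;\geq\;p_t(r):=\frac{(\Lambda^r\bar V)(t)}{P(t)}\qquad(0<t<\rho).\eqno(3)$$
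For each $t$, the function $p_t$ is a probability distribution on the integers
$r\geq0$. Summing (3) at a single value of $t$ only gives $P_{LX}(t)\geq1$. We will
use different values of $t$ for different summands.

We need to know that $P(t)$ is unbounded near $\rho$. This is a theorem of Anick
\cite{An2}; we include a proof.

\vspace{3mm}\noindent{\bf Lemma 4.} {\it Let $h=\dim H^*(X)$. For $0<t<\rho$,
$$P(t)\;\geq\;\frac1{Nh\,\log(\rho/t)}\,.$$}

\noindent{\bf Proof.} For $n\geq0$ let $\mathcal P_n\subset\mathcal P$ be the
submodule $\Lambda V\otimes(\Lambda\bar V)^{\leq n}$, where the superscript refers
to the degree. Put $Q_n=\mathcal P/\mathcal P_n$. Both are minimal modules.

By Lemma 2, $H(\mathcal P_n)$ vanishes above degree $n+N$. Since
$H(\mathcal P)=\Q$, the long exact sequence shows that $H(Q_n)$ vanishes in degrees
$\geq n+N$. Put $R_n=\sum_{k>n}u_kt^k$. The first inequality of Lemma 2, restricted
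to degrees less than $n+N$, gives $H(Q_n)(t)\leq h\,(R_n-R_{n+N})$. The second one
then gives
$$R_n\;\leq\;h\,P(t)\,(R_n-R_{n+N})\,.$$
Thus $R_{n+N}\leq e^{-1/(hP(t))}R_n$, and so
$u_kt^k=O\big(e^{-k/(NhP(t))}\big)$. This implies $\rho\geq t\,e^{1/(NhP(t))}$.
\hfill$\square$

\vspace{3mm}\noindent{\bf Proof of Theorem 2.} By Theorem 1 we have $\rho<1$. Put
$b=1/(1-\rho)$. To each element $\bar v$ of a homogeneous basis of $\bar V$ attach
the number $x=t^{|\bar v|}<\rho$. Then
$$\sum_rp_t(r)z^r=\prod_{|\bar v|\ {\rm odd}}\frac{1+zx}{1+x}
\prod_{|\bar v|\ {\rm even}}\frac{1-x}{1-zx}\,.$$
Hence $p_t$ has mean and variance
$$\mu(t)=\sum_{\rm odd}\frac x{1+x}+\sum_{\rm even}\frac x{1-x}\,,\qquad
\sigma^2(t)=\sum_{\rm odd}\frac x{(1+x)^2}+\sum_{\rm even}\frac x{(1-x)^2}\,.$$
Comparing term by term, we find
$$\sigma^2(t)\leq b\,\mu(t)\,,\qquad\log P(t)\leq2\mu(t)\,.\eqno(4)$$

The function $\mu$ is continuous and strictly increasing on $[0,\rho)$, with
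$\mu(0)=0$. By (4) and Lemma 4 it is unbounded. For $j\geq1$ define $t_j$ by
$\mu(t_j)=8bj^2$, and put
$$I_j=\{\,r\geq0\;:\;|r-8bj^2|<4bj\,\}\,.$$
These sets of integers are pairwise disjoint. Since $\sigma^2(t_j)\leq8b^2j^2$,
Chebyshev's inequality gives $p_{t_j}(I_j)\geq1/2$.

Let $0<t<\rho$ and $J=\lfloor\sqrt{\mu(t)/(8b)}\rfloor$, so that $t_j\leq t$ for
$j\leq J$. Each $T_r$ is nondecreasing. By (3),
$$P_{LX}(t)\;\geq\;\sum_{j=1}^J\;\sum_{r\in I_j}T_r(t_j)\;\geq\;
\sum_{j=1}^Jp_{t_j}(I_j)\;\geq\;\frac J2\,.$$
By (4), $J\geq\frac14\sqrt{(1-\rho)\log P(t)}-1$. This proves the first assertion.

Now take $t=\rho\,e^{-1/n}$. Lemma 4 gives $P(t)\geq n/(Nh)$. So there is $c'>0$
such that, for all large $n$,
$$\sum_kb_k(LX)\,\rho^k\,e^{-k/n}\;\geq\;c'\sqrt{\log n}\,.\eqno(5)$$
On the other hand, splitting the sum at $k=n$ shows that
$$\sum_{k\geq2}\frac{e^{-k/n}}{k\sqrt{\log k}}=O\big(\sqrt{\log n}\big)\,.$$
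If $b_k(LX)\,\rho^k\,k\sqrt{\log k}$ tended to zero, the left side of (5) would be
$o(\sqrt{\log n})$. This sequence therefore has a positive upper limit, which is the
second assertion. \hfill$\square$

\section{Closed geodesics and entropy}

The passage from loop space homology to geodesics is classical, and goes back to
Morse, Berger--Bott and Gromov; see \cite[Chapter 5]{P}. Only the estimates that we
feed into it are new.

\vspace{3mm}\noindent{\bf Proof of Proposition 2.} (1) For a bumpy metric, the
nonconstant critical points of the energy form nondegenerate circles. A circle of
index $j$ has rational local homology only in degrees $j$ and $j+1$, of dimension at
most one in each. The constant loops contribute nothing above degree $N$. For $k>N$
the Morse inequalities therefore give at least $b_k(LM)$ circles of index $k-1$ or
$k$. We conclude with Theorems 1 and 2.

(2) Let $n_T(p,q)$ be the number of geodesic segments from $p$ to $q$ of length at
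most $T$. For a smooth metric on a closed manifold, Ma\~n\'e \cite{Ma} proved that
$$h_{\rm top}=\lim_{T\to\infty}\frac1T\log\int_{M\times M}n_T(p,q)\,dp\,dq\,.$$
By Myers' argument, a segment of length greater than $\pi$ has positive index.
Cutting into $k+1$ equal pieces, we see that a segment of index at most $k$ has
length at most $\pi(k+1)$.

Almost every pair $(p,q)$ is nonconjugate. For such a pair the Morse inequalities on
the space of paths from $p$ to $q$ give $n_{\pi(k+1)}(p,q)\geq u_k$. Since
$\limsup k^{-1}\log u_k=\alpha$, Theorem 1 yields
$$h_{\rm top}\;\geq\;\frac\alpha\pi\;>\;\frac1{300\pi N^2}\;>\;\frac1{1000N^2}\,.$$
\hfill$\square$

\end{document}
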